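\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{xcolor}
\usepackage[colorlinks=true,
            linkcolor=blue!50!black,
            citecolor=blue!50!black,
            urlcolor=blue!50!black,
            breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\size}{\mathrm{size}}
\newcommand{\CdM}{C_{\mathrm{dM}}}

\title{Formula and circuit minimization are \\ \(\Sigma_2^p\)-hard to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Minimum Equivalent Expression problem one has to decide whether a
given propositional formula can be rewritten using at most \(k\) variable
occurrences. A recent note of Jaakkola shows that this problem is
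\(\Sigma_2^p\)-complete under many-one reductions. We prove that it is
\(\Sigma_2^p\)-hard, under the same reductions, even to approximate the
minimum size within a factor of \(\Omega(\log^2 N)\), where \(N\) is the
size of the input formula. This holds over every finite complete basis and
for every fixed depth at least three. We also prove that the Minimum
Equivalent Circuit problem is \(\Sigma_2^p\)-complete under many-one
reductions, and \(\Sigma_2^p\)-hard to approximate within some constant
factor greater than one.
\end{abstract}

\section{Introduction}

Given a propositional formula and a bound \(k\), the Minimum Equivalent
Expression (MEE) problem is to decide whether the same function can be
expressed with at most \(k\) variable occurrences. The Minimum Equivalent
Circuit (MEC) problem is the corresponding question for Boolean circuits and
their number of gates. Both ask whether \emph{some} small object is correct
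on \emph{all} assignments, and so both lie in \(\Sigma_2^p\).

Matching lower bounds have come slowly. MEE appears as an open problem in the
book of Garey and Johnson~\cite{GJ}, and Hemaspaandra and
Wechsung~\cite{HW} proved it hard for parallel access to NP. For DNF
formulas, Umans obtained \(\Sigma_2^p\)-completeness~\cite{Umans2001} as well
as hardness of approximation~\cite{Umans1999}; see also~\cite{DU}. Buchfuhrer
and Umans~\cite{BU} proved completeness under Turing reductions for MEE and
for its restriction to any fixed depth \(d\geq3\). In October 2026,
Jaakkola~\cite{Jaakkola} presented a many-one reduction for MEE itself, that
is, for exact minimization of formulas of unbounded depth over
\(\{\land,\lor,\neg\}\). The reductions in~\cite{BU,Jaakkola} need an almost
exact count of variable occurrences, and they do not apply to circuits. The
discussion of circuit synthesis in~\cite{FKM} likewise starts from the case
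of fan-out one. We know of no earlier proof of \(\Sigma_2^p\)-hardness for
approximating MEE within a constant factor, or for MEC with a fixed basis and
unrestricted fan-out.

In this note we prove both, and for formulas we obtain a growing factor.
Theorem~\ref{thm:formula} gives a many-one reduction whose positive instances
have depth-three formulas of size \(k\), while its negative instances need
size \(\Omega(k\log^2N)\) at any depth and over any fixed finite basis. It
contains the theorem of~\cite{Jaakkola} and makes the bounded-depth results
of~\cite{BU} many-one. Theorem~\ref{thm:circuit} shows that MEC is
\(\Sigma_2^p\)-complete, with a gap of \(1+\varepsilon\). We leave open
whether either gap can be made polynomial.

Several ingredients are borrowed. Both reductions start from a gap version of
Succinct Set Cover, which we derive by the disperser method of
Umans~\cite{Umans1999}. As in~\cite{BU,Jaakkola}, we weight variables, and we
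use a guard outside of which a long disjunction can be shortened to a cover.
Instead of analyzing the shape of an optimal formula, we then turn any small
formula into a multiparty protocol. This step adapts the lower bounds for
oblivious branching programs of Alon and Maass~\cite{AM} and of Babai, Nisan
and Szegedy~\cite{BNS}; see also~\cite{HR}. For circuits we use an idea of
Ilango, Loff and Oliveira~\cite{ILO}, who control the cost of an auxiliary
circuit by making its gates outputs of a multi-output function. The main new
step is Lemma~\ref{lem:chains}, which achieves the same effect with a single
output. Its proof counts subfunctions in the manner of
Schnorr~\cite{Schnorr}. Variables that an optimal circuit must read only once
are also exploited in~\cite{Ilango,CDJ}, where the input is a truth table.
Our results say nothing about truth-table inputs.

The motivation given in~\cite{Jaakkola} is that a smallest equivalent formula
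is an optimal global explanation of a classifier. In those terms, no
polynomial-time algorithm with access to a SAT solver can always find an
explanation within a constant factor of the optimum, unless
\(\mathrm{P}^{\mathrm{NP}}=\Sigma_2^p\).

\medskip

\noindent\textbf{Use of AI.}
The proofs and the text of this note were produced by Claude, an AI model.
They have not been checked with a proof assistant.

\section{Preliminaries}

We write \([n]:=\{1,\dots,n\}\), and logarithms are to base two. A
\textbf{formula} is built from variables and the constants \(\top,\bot\)
using \(\neg,\land,\lor\). It has \textbf{depth three} if it is a disjunction
of conjunctions of disjunctions of literals. In a
\(\Delta\)-\textbf{formula}, every Boolean function of at most \(\Delta\)
arguments is allowed as a connective. In all cases \(\size(\phi)\) counts the
occurrences of variables in \(\phi\). The least size of a formula equivalent
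to \(\phi\) is \(L(\phi)\), and the least size of an equivalent
\(\Delta\)-formula is \(L_\Delta(\phi)\).

A \textbf{circuit} is a directed acyclic graph whose \textbf{nodes} are
variables and gates. Each gate has two incoming wires and applies an
arbitrary binary Boolean operation. The \textbf{fan-out} of a node is its
number of outgoing wires. Let \(C(\phi)\) be the least number of gates in a
circuit for \(\phi\). Let \(\CdM(\phi)\) be the least number of gates,
negations included, when the gates are \(\land,\lor,\neg\) instead. The
notation \(\pm f\) means ``\(f\) or \(\neg f\)''. Our two problems are as
follows.

\begin{center}
\fbox{%
\begin{minipage}{0.92\linewidth}
\textsc{Minimum Equivalent Expression / Circuit (MEE / MEC)}

\medskip
\textbf{Input:} A formula (for MEE) or a circuit (for MEC) \(\phi\), and a
bound \(k\in\mathbb{N}\).

\smallskip
\textbf{Question:} Does \(L(\phi)\leq k\) (for MEE) or \(C(\phi)\leq k\)
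(for MEC) hold?
\end{minipage}%
}
\end{center}

\noindent It is \(\Sigma_2^p\)-\textbf{hard to distinguish} two cases if, for
every language in \(\Sigma_2^p\), some polynomial-time computable map sends
members to the first case and non-members to the second.

We need two known results. In a \textbf{number-on-the-forehead protocol},
\(\kappa\geq2\) players evaluate a function of a Boolean
\(D\times\kappa\) matrix \(\xi\) by broadcasting bits. Player \(j\) sees all
columns except the \(j\)th. The following bound for set disjointness is due
to Rao and Yehudayoff~\cite{RY}.

\begin{lemma}\label{lem:nof}
There is an absolute constant \(c_0>0\) such that every deterministic
number-on-the-forehead protocol for
\(\bigvee_{a\in[D]}\bigwedge_{j\in[\kappa]}\xi_{a,j}\) uses at least
\(c_0D/4^\kappa\) bits in the worst case.
\end{lemma}

\noindent The second result is a standard property of expanders.

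\begin{lemma}\label{lem:expander}
For every perfect square \(n\), one can construct in time polynomial in \(n\)
a graph on \([n]\) of maximum degree at most \(8\) in which deleting fewer
than \(n/21\) vertices always leaves a connected component with more than
\(n/2\) vertices.
\end{lemma}

\begin{proof}
The Margulis--Gabber--Galil multigraph on \(n\) vertices is \(8\)-regular and
has second eigenvalue at most \(5\sqrt2\); see~\cite{GG}
and~\cite[Section~8]{HLW}. Hence at least
\((8-5\sqrt2)|U|/2\geq2|U|/5\) edges leave any set \(U\) of at most \(n/2\)
vertices. If deleting \(X\) leaves only components of at most \(n/2\)
vertices, summing over them gives \(2(n-|X|)/5\leq8|X|\), so
\(|X|\geq n/21\). Loops and repeated edges can be discarded.
\end{proof}

\section{Main result for formulas}

Our first theorem strengthens the main theorem of~\cite{Jaakkola}.

\begin{theorem}\label{thm:formula}
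There is a constant \(c>0\) such that the following holds for every fixed
\(\Delta\geq2\). Given a depth-three formula \(\phi\) of size \(N\) and an
integer \(k\geq1\), it is \(\Sigma_2^p\)-hard to distinguish between these
cases:
\begin{itemize}
\item \(\phi\) is equivalent to a depth-three formula of size at most \(k\);
\item \(L_\Delta(\phi)>k\cdot\max\{1,\,c\log^2N\}\).
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:formula}
Each of the following problems is \(\Sigma_2^p\)-complete under
polynomial-time many-one reductions, and its optimum is \(\Sigma_2^p\)-hard
to approximate within a factor of \(\Omega(\log^2N)\): MEE, MEE for formulas
of any fixed depth \(d\geq3\), and MEE for formulas with constants over any
fixed finite complete basis.
\end{corollary}

\begin{proof}
In each model a formula of size \(k\) can be simplified to have \(O(k+1)\)
nodes, which gives membership in \(\Sigma_2^p\). Hardness of the first two
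problems is immediate from the theorem. A complete basis contains a
non-monotone function and a non-affine function. Substituting constants turns
the former into negation and the latter into a binary conjunction, up to
negations. So formulas can be translated into the basis without changing
their size, and the theorem applies with \(\Delta\) the largest arity in the
basis.
\end{proof}

We will reduce from a gap version of Succinct Set Cover, stated in its dual
form.

\begin{center}
\fbox{%
\begin{minipage}{0.92\linewidth}
\textsc{Gap Succinct Hitting Set (GSHS)}

\medskip
\textbf{Input:} An integer \(g\geq2\) and a 3-CNF formula
\(\theta(s_1,\dots,s_n,\bar y)\), where \(n\geq g^2\) is a perfect square.
Call \(S\subseteq[n]\) \textbf{admissible} if \(\theta\) is satisfiable with
\((s_1,\dots,s_n)\) set to the characteristic vector of \(S\).

\smallskip
\textbf{Positive instances:} Some non-empty \(I\subseteq[n]\) with
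\(|I|\leq n/g\) meets every admissible set.

\smallskip
\textbf{Negative instances:} Every \(S\subseteq[n]\) with \(|S|\geq n/g\) is
admissible.
\end{minipage}%
}
\end{center}

\noindent Fix a \(\Sigma_2^p\)-complete language \(A\) for the rest of the
note. The next lemma follows the method of~\cite{Umans1999}. We include a
proof because we need this particular form of the negative case.

\begin{lemma}\label{lem:gshs}
Given a word \(x\) and an integer \(g\geq2\), one can compute in time
polynomial in \(|x|+g\) an instance \((g,\theta)\) of GSHS that is positive
if \(x\in A\) and negative if \(x\notin A\).
\end{lemma}

\begin{proof}
There are a polynomial-time predicate \(R\) and a length \(\ell\geq1\),
polynomial in \(|x|\), such that
\[
x\in A\iff\exists w\in\{0,1\}^\ell\ \forall z\in\{0,1\}^\ell\ R(x,w,z).
\]
Let \(M\) be the least power of four with \(M\geq\ell g\), and let \(Q\) be
the least power of two with \(Q\geq\ell gM\). Take the field \(\mathbb F\)
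with \(Q\) elements and a surjective \(\mathbb F_2\)-linear map
\(\pi:\mathbb F\to\mathbb F_2^{\log M}\). Put \(n:=Q^2M\) and identify
\([n]\) with \(\mathbb F^2\times\mathbb F_2^{\log M}\). For a non-empty
binary word \(u\) of length at most \(\ell\), let
\(P_u(X):=\sum_iu_iX^{i-1}\) and
\[
E(u):=\{(a,b,\pi(bP_u(a)))\mid a,b\in\mathbb F\}.
\]
Thus \(|E(u)|=Q^2\). If \(u\neq u'\) have the same length, then
\(P_u(a)=P_{u'}(a)\) for at most \(\ell\) values of \(a\). For any other
\(a\), the third coordinates agree for exactly \(Q/M\) values of \(b\). Hence
\[
|E(u)\cap E(u')|\leq\ell Q+Q^2/M\leq(1+1/g)\,Q^2/M.
\]

Suppose that \(|S|\geq n/g\) and that \(r\geq1\) words \(u\) of the same
length satisfy \(E(u)\cap S=\emptyset\). For each point outside \(S\), count
how many of these \(r\) sets contain it. The Cauchy--Schwarz inequality
applied to these counts gives
\[
(rQ^2)^2\leq(1-1/g)\,Q^2M\,\bigl(rQ^2+r^2(1+1/g)\,Q^2/M\bigr).
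\]
Therefore \(r\leq M+(1-1/g^2)r\), that is, \(r\leq Mg^2\).

Say that \(w\in\{0,1\}^\ell\) \emph{avoids} \(S\) if
\(E(u)\cap S=\emptyset\) for all non-empty prefixes \(u\) of \(w\). If
\(|S|\geq n/g\), we can list all words avoiding \(S\) in polynomial time by
extending prefixes bit by bit, since at most \(Mg^2\) prefixes of each length
survive. Consequently the property
\begin{quote}
\(|S|\geq n/g\), and for every \(w\) avoiding \(S\) there is a \(z\) with
\(\neg R(x,w,z)\)
\end{quote}
has certificates that can be checked in polynomial time. The Cook--Levin
construction yields a 3-CNF formula \(\theta\) whose admissible sets are
exactly the sets with this property.

If \(x\notin A\), every \(S\) with \(|S|\geq n/g\) is admissible. If
\(x\in A\) with witness \(w\), let \(I\) be the union of the sets \(E(u)\)
over the non-empty prefixes \(u\) of \(w\). Then
\(|I|\leq\ell Q^2\leq n/g\). The witness \(w\) avoids every set disjoint from
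\(I\), so no such set is admissible.
\end{proof}

\subsection{The reduction}

Fix \(\Delta\), and choose \(\kappa_0\geq3\) such that
\begin{equation}\label{eq:kappa}
64\Delta\kappa^52^{8\kappa}+1<c_02^{12\kappa}
\qquad\text{for all }\kappa\geq\kappa_0.
\end{equation}
Given \(x\), let \(\kappa\geq\kappa_0\) be least such that
\(m:=2^{20\kappa}\geq|x|\). Apply Lemma~\ref{lem:gshs} with \(g=m\) to obtain
\(\theta\) and \(n\).

For each \(b\in[m]\), take a copy \(\theta_b\) of \(\theta\) over fresh
variables \(s_{b,1},\dots,s_{b,n},\bar y_b\). We also use variables
\(p_{b,i}\), \(q_{b,i}\) and \(r_{a,b}\) for \(a,b\in[m]\) and \(i\in[n]\).
The variables \(p_{b,i},q_{b,i}\) are \textbf{heavy}, and all others are
\textbf{light}. Define
\[
\delta_b:=\neg\theta_b\lor
\bigvee_{i\in[n]}(s_{b,i}\land\neg p_{b,i}\land\neg q_{b,i})\lor
\Bigl(\Bigl(\bigvee_{i\in[n]}p_{b,i}\Bigr)\land
\Bigl(\bigvee_{i\in[n]}q_{b,i}\Bigr)\Bigr),
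\]
where \(\neg\theta_b\) is written as a DNF formula. For non-empty
\(I\subseteq[n]\), put
\[
\psi_I:=\bigvee_{b\in[m]}\delta_b\ \lor\
\bigvee_{a\in[m]}\bigwedge_{b\in[m]}
\Bigl(r_{a,b}\lor\bigvee_{i\in I}p_{b,i}\Bigr).
\]

The idea is as follows. When \(\delta_b\) is false, the \(b\)th block of heavy
variables stores one bit, repeated at all positions of an admissible set. The
last part of \(\psi_{[n]}\) applies to these bits a monotone DNF formula
selected by the variables \(r_{a,b}\). A small hitting set gives a cheap way
to read the bits. In a negative instance, on the other hand, we may choose
where to store each bit \emph{after} seeing a candidate formula, and so hide
the bit from a part of that formula.

Let \(W\) be the number of occurrences of light variables in \(\psi_I\),
which does not depend on \(I\). Obtain \(\psi_I^*\) from \(\psi_I\) by
substituting for each heavy variable a disjunction of \(W\) new variables of
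its own. A negated heavy variable becomes a conjunction of negated variables,
so \(\psi_I^*\) has depth three. The reduction returns
\[
\phi:=\psi_{[n]}^*,\qquad k:=6mnW.
\]
It runs in polynomial time, since \(m=O(|x|+1)\). Moreover,
\(N:=\size(\phi)\leq m^e\) for a constant \(e\) that depends only on \(A\).
With \(c:=1/(2400e^2)\) we get
\begin{equation}\label{eq:gap}
\kappa^2/6\geq\max\{1,\,c\log^2N\}.
\end{equation}
We will see that \(x\in A\) if and only if
\(L_\Delta(\phi)\leq k\kappa^2/6\), and that from left to right one even gets
a depth-three formula of size at most \(k\).

\subsection{Left to right direction}

Let \(x\in A\), and let \(I\) be a non-empty set of size at most \(n/m\) that
meets every admissible set. To see that \(\psi_I\equiv\psi_{[n]}\), it is
enough to consider an assignment that falsifies every \(\delta_b\). For each
\(b\), the set \(S_b:=\{i\mid s_{b,i}=1\}\) is then admissible. If some
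\(p_{b,i}\) is true, then \(q_{b,1},\dots,q_{b,n}\) are all false. It follows
that \(p_{b,i'}\) is true for every \(i'\in S_b\), and in particular for some
\(i'\in I\). So \(\bigvee_{i\in I}p_{b,i}\) and
\(\bigvee_{i\in[n]}p_{b,i}\) have the same value, as required.

Hence \(\phi\) is equivalent to the depth-three formula \(\psi_I^*\), and
\[
\size(\psi_I^*)=(4mn+m^2|I|)W+W\leq6mnW=k.
\]

\subsection{Right to left direction}

We argue by contraposition. Let \(x\notin A\), so that every set of size at
least \(n/m\) is admissible. A leaf of a formula is \emph{heavy} if it is
labelled by a heavy variable.

\medskip

\noindent\textbf{Claim.}\quad
\emph{Every \(\Delta\)-formula equivalent to \(\psi_{[n]}\) has more than
\(\kappa^2mn\) heavy leaves.}

\begin{proof}
Suppose that \(\chi\equiv\psi_{[n]}\) has at most \(\kappa^2mn\) heavy
leaves. We will construct a protocol that violates Lemma~\ref{lem:nof}. Put
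\[
\rho:=2^{-4\kappa},\qquad t:=\frac{\rho^2mn}{64\kappa^3}\geq1,
\qquad D:=2^{14\kappa}.
\]

\emph{Cutting the formula.}
We partition the syntax tree of \(\chi\) into connected \emph{pieces} with at
most \(t\) heavy leaves each. As long as more than \(t\) heavy leaves remain,
take a lowest node with more than \(t\) remaining heavy leaves below it, and
detach the remaining subtrees at its children as pieces. What is left at the
end is the last piece. Each round creates at most \(\Delta\) pieces and
removes more than \(t\) heavy leaves. So the number of pieces is at most
\begin{equation}\label{eq:pieces}
\Delta\kappa^2mn/t+1=64\Delta\kappa^52^{8\kappa}+1.
\end{equation}

\emph{Distributing the pieces.}
Call a pair \((b,i)\in[m]\times[n]\) a \emph{cell}. Its leaves are those
labelled by \(p_{b,i}\) or \(q_{b,i}\). A cell is \emph{rare} if it has at
most \(2\kappa^2\) leaves. At least \(mn/2\) cells are rare.

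Give each piece to one of \(\kappa\) players, uniformly and independently at
random. Player \(j\) \emph{misses} a cell if none of its leaves lies in a
piece of that player. Let \(X_j\) count the rare cells that player \(j\)
misses. As \((1-1/\kappa)^{2\kappa^2}\geq4^{-2\kappa}=\rho\), we have
\(\mathbb E[X_j]\geq\rho mn/2\). The events of missing two cells are
independent unless some piece contains leaves of both. A rare cell shares a
piece with at most \(2\kappa^2t\) cells, itself included, so
\(\mathrm{Var}[X_j]\leq2\kappa^2tmn\). Chebyshev's inequality gives
\[
\Pr[X_j<\rho mn/4]\leq\frac{32\kappa^2t}{\rho^2mn}=\frac1{2\kappa}.
\]
We can therefore fix an allocation in which every player misses at least
\(\rho mn/4\) cells.

Say that \(b\in[m]\) is \emph{hidden} from player \(j\) if that player misses
\((b,i)\) for at least \(n/m\) values of \(i\). The indices that are not
hidden account for at most \(n\) missed cells altogether, and each hidden
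index accounts for at most \(n\). Thus at least
\[
\rho m/4-1=2^{16\kappa-2}-1\geq\kappa D
\]
indices are hidden from each player. Greedily choose pairwise distinct
indices \(b(a,j)\), for \(a\in[D]\) and \(j\in[\kappa]\), with \(b(a,j)\)
hidden from player \(j\).

\emph{The protocol.}
We turn a Boolean \(D\times\kappa\) matrix \(\xi\) into an assignment. For
\(b=b(a,j)\), let \(S_b\) consist of those \(i\) for which player \(j\) misses
\((b,i)\), and set
\[
(p_{b,i},q_{b,i}):=
\begin{cases}
(\xi_{a,j},\neg\xi_{a,j}),&i\in S_b,\\
(0,0),&i\notin S_b.
\end{cases}
\]
For every other \(b\), let \(S_b:=[n]\) and \((p_{b,i},q_{b,i}):=(0,1)\) for
all \(i\). Each \(S_b\) is admissible, so we can fix the variables of
\(\theta_b\) so that they encode \(S_b\) and satisfy \(\theta_b\). Now every
\(\delta_b\) is false, whatever \(\xi\) is. For \(a\in[D]\), let
\(r_{a,b}=0\) exactly when \(b\in\{b(a,1),\dots,b(a,\kappa)\}\). For \(a>D\),
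let \(r_{a,b}:=r_{1,b}\). Under this assignment \(\chi\) has the value
\[
\bigvee_{a\in[D]}\bigwedge_{j\in[\kappa]}\xi_{a,j}.
\]

No leaf in a piece of player \(j\) depends on the \(j\)th column of \(\xi\).
The players can therefore evaluate \(\chi\) from the bottom up, with the owner
of each piece broadcasting the value at its root. This costs one bit per
piece. By~\eqref{eq:kappa} and~\eqref{eq:pieces}, the total is less than
\(c_02^{12\kappa}=c_0D/4^\kappa\), contrary to Lemma~\ref{lem:nof}.
\end{proof}

It remains to undo the weighting, which we do as in~\cite{BU}. Let \(\chi\)
be a \(\Delta\)-formula equivalent to \(\phi\). Among the \(W\) replacements
of each heavy variable, keep one that occurs least often in \(\chi\) and
substitute \(\bot\) for the others. After renaming, we obtain a
\(\Delta\)-formula equivalent to \(\psi_{[n]}\) with at most
\(\size(\chi)/W\) heavy leaves. By the claim,
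\[
\size(\chi)>\kappa^2mnW=k\kappa^2/6.
\]
Together with~\eqref{eq:gap}, this proves Theorem~\ref{thm:formula}.

\section{Main result for circuits}

A circuit can compute each disjunction \(\bigvee_ip_{b,i}\) once and reuse
it, so circuits call for a different reduction.

\begin{theorem}\label{thm:circuit}
Let \(\varepsilon:=10^{-9}\). Given a formula \(\phi\) and an integer \(k\),
it is \(\Sigma_2^p\)-hard to distinguish between \(\CdM(\phi)\leq k\) and
\(C(\phi)>(1+\varepsilon)k\). In particular, \(\mathrm{MEC}\) is
\(\Sigma_2^p\)-complete under polynomial-time many-one reductions.
\end{theorem}

\noindent The first case is about \(\CdM\) and the second about \(C\), so the
conclusion also holds for circuits over \(\{\land,\lor,\neg\}\), whether or
not negations are counted. We have not tried to optimize \(\varepsilon\).

\subsection{The reduction}

Given \(x\), apply Lemma~\ref{lem:gshs} with \(g=600\), and take the graph on
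\([n]\) from Lemma~\ref{lem:expander}. Let \(E\) be the set of ordered pairs
of adjacent vertices, so that \(1\leq|E|\leq8n\). Call \(S\subseteq[n]\)
\textbf{good} if it is non-empty, is admissible, and induces a connected
subgraph. By the Cook--Levin construction, we can compute a 3-CNF formula
\(\eta(t_1,\dots,t_n,\bar y)\) such that values of \(t_1,\dots,t_n\) extend to
a satisfying assignment exactly when \(\{i\mid t_i=0\}\) is good. Let \(T\) be
four plus the number of connectives in \(\eta\).

Take new variables \(p_{b,i},q_{b,i}\) for \(b\in[T]\) and \(i\in[n]\), and
define
\[
\alpha:=\bigwedge_{b\in[T],\,i\in[n]}\bigl((p_{b,i}\lor q_{b,i})\lor t_i\bigr),
\qquad
\beta:=\bigvee_{b\in[T],\,(i,i')\in E}(p_{b,i}\land q_{b,i'}),
\]
where the long conjunction and disjunction are bracketed from the left. Let
\(f_1,\dots,f_m\) be the subformulas of \(\alpha\) and \(\beta\) other than
variables. A single circuit with \(m\) gates, each of them \(\land\) or
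\(\lor\), computes all of them, and
\[
nT\leq m\leq19nT.
\]
The functions \(f_1,\dots,f_m\) are pairwise distinct. Indeed, those that
depend on some \(t_i\) depend on pairwise different sets of variables, and the
others have pairwise different sets of prime implicants. They are also
monotone and depend on at least two variables each. So none of them is a
constant, a literal, or the negation of another.

For non-empty \(I\subseteq[n]\), put
\[
h_I:=\eta\land\alpha\land\neg\beta\land
\bigvee_{b\in[T],\,i\in I}(\neg t_i\land p_{b,i}),
\qquad\text{and let}\qquad f_0:=h_{[n]}.
\]
Once \(f_1,\dots,f_m\) are available, \(f_0\) will be cheap exactly when
\(x\in A\). To make a circuit with one output compute nearly all of these
functions, we pass each of them through a long alternating chain. Put
\[
\ell_0:=30m+10,\qquad\ell_1=\dots=\ell_m:=2\cdot10^5,\qquad
\Lambda:=\sum_{j=0}^m\ell_j.
\]
Using new \textbf{chain variables} \(z_{j,1},\dots,z_{j,\ell_j}\), define
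\begin{equation}\label{eq:chains}
\gamma_j:=\bigl(\cdots(((f_j\lor z_{j,1})\land z_{j,2})\lor z_{j,3})
\cdots\bigr)\land z_{j,\ell_j},
\qquad
\phi:=\bigvee_{j=0}^m\gamma_j.
\end{equation}
The reduction returns the formula \(\phi\), which has polynomial size, and the
bound
\[
k:=\Lambda+2m+\lfloor nT/100\rfloor.
\]
Since \(k\leq200043\,m<4\cdot10^6\,nT\), we have
\begin{equation}\label{eq:slack}
(1+\varepsilon)k<\Lambda+2m+nT/50.
\end{equation}

\subsection{Left to right direction}

Let \(x\in A\), and let \(I\) be a non-empty set of size at most \(n/600\)
that meets every admissible set. We check that \(h_I\equiv f_0\). Consider an
assignment satisfying \(\eta\land\alpha\land\neg\beta\). Then
\(S:=\{i\mid t_i=0\}\) is good. Suppose that \(p_{b,i}=1\) for some
\(i\in S\), and let \(i'\in S\) be adjacent to \(i\). From \(\neg\beta\) we get
\(q_{b,i'}=0\), and then \(\alpha\) gives \(p_{b,i'}=1\). As \(S\) is
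connected, \(p_{b,i'}=1\) for all \(i'\in S\), and in particular for some
\(i'\in S\cap I\). Thus \(f_0\) implies \(h_I\), and the converse is clear.

Now compute \(f_1,\dots,f_m\), which include \(\alpha\) and \(\beta\), with
\(m\) gates. Then \(h_I\) needs at most \(T+3|I|T\leq nT/100\) further gates,
negations included. The chains take \(\Lambda\) gates and their disjunction
takes \(m\). Hence \(\CdM(\phi)\leq k\).

\subsection{Right to left direction}

We begin with a lemma about chains, which holds for arbitrary functions.

\begin{lemma}\label{lem:chains}
Let \(f_0,\dots,f_m\) be non-constant Boolean functions over a set \(\Phi\) of
variables, let \(\ell_0,\dots,\ell_m\geq4\) be even numbers with sum
\(\Lambda\), and define \(\phi\) by~\eqref{eq:chains}. Suppose that
\(C(\phi)\leq\Lambda+B\), where \(B\geq0\). Then there is a set
\(J\subseteq\{0,\dots,m\}\) with
\[
\sum_{j\notin J}\ell_j\leq10B+8,
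\]
and a circuit over \(\Phi\) with at most \(C(\phi)-\Lambda-|J|+1\) gates that
has a node computing \(\pm f_j\) for every \(j\in J\).
\end{lemma}

\begin{proof}
The \emph{parity} of \(z_{j,l}\) is that of \(l\). The \emph{neutral} value of
a chain variable is \(0\) if it is odd and \(1\) if it is even. The other
value is its \emph{blocking} value. We first record a property of \(\phi\).

\begin{quote}
\((\ast)\) Let \(z\neq z'\) be chain variables, where \(z'\) is not a later
variable of the chain of \(z\). Then the remaining variables can be fixed so
that \(\phi\), as a function of \((z,z')\), equals \(z\).
\end{quote}

\noindent Let \(z\) lie in chain \(j\) and have neutral value \(\nu\). In the
other chains, set every variable except \(z'\) to \(0\). These chains have
length at least four, so they evaluate to \(0\) regardless of \(z'\). Fix
\(\Phi\) so that \(f_j=\nu\). If \(z\) has an immediate predecessor and this
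predecessor is not \(z'\), give it its blocking value, which is \(\nu\). Make
all other variables of chain \(j\), apart from \(z\) and \(z'\), neutral. The
value that gets combined with \(z\) is then \(\nu\) regardless of \(z'\),
which proves \((\ast)\).

Take a circuit for \(\phi\) with \(C(\phi)\) gates. By minimality, the
operation of each gate depends on both arguments, the two wires entering a
gate come from different nodes, and each gate except the output has positive
fan-out. By \((\ast)\), each chain variable has positive fan-out too.

\emph{Links.}
Call a chain variable \(z\) \emph{private} if its fan-out is one, and write
\(G(z)\) for the gate it feeds. Different private variables feed different
gates. Otherwise every restriction of \(\phi\) to these two variables would
depend on both or on neither, contrary to \((\ast)\). For private \(z,z'\),
say that there is a \emph{link} \(z\to z'\) if \(G(z)\) has fan-out one and
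feeds \(G(z')\).

Most chain variables have an outgoing link. The circuit has \(2C(\phi)\)
wires. Among the \(\Lambda\) chain variables and the \(C(\phi)-1\) non-output
gates, the number with fan-out at least two is therefore at most
\[
2C(\phi)-(\Lambda+C(\phi)-1)\leq B+1.
\]
In particular, all but at most \(2B+1\) gates have the form \(G(z)\). If a
chain variable \(z\) has no outgoing link, then \(z\) or \(G(z)\) has fan-out
at least two, or \(G(z)\) is the output, or \(G(z)\) feeds one of these
exceptional gates. So there are at most \((B+1)+1+2(2B+1)=5B+4\) such
variables. No variable has two incoming links. Hence all but at most
\(10B+8\) chain variables \(z\) start a path \(z\to z'\to z''\).

\emph{Paths of links.}
Consider a path \(z_1\to\dots\to z_r\), and let \(w\) be the other node that
feeds \(G(z_1)\). As the circuit is acyclic, \(w\) does not depend on
\(z_1,\dots,z_r\). These variables reach the output only through \(G(z_r)\).
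This gives a second property.

\begin{quote}
\((\ast\ast)\) After all variables except \(z_1,\dots,z_r\) are fixed,
\(\phi\) is constant or equals \(\pm G(z_r)\). The function of
\(z_1,\dots,z_r\) computed by \(G(z_r)\) is determined by the value of \(w\).
\end{quote}

\noindent Let \(z\to z'\), and fix all other variables. If \(\phi\) depends on
\(z\), then \(G(z)=\pm z\), so \(G(z')\) depends on \(z'\), and by
\((\ast\ast)\) so does \(\phi\). In view of \((\ast)\), the variable \(z'\)
must be a later variable of the same chain as \(z\).

Next suppose that the variables of a path \(z\to z'\to z''\) in chain \(j\)
all have the same parity. Let \(\circ\) be their connective in \(\gamma_j\),
and let \(\nu\) be their neutral value. Set the other chains to \(0\), make
\(f_j=\nu\), and make the rest of chain \(j\) neutral. Then \(\phi\) becomes
\(z\circ z'\circ z''\). If we switch the immediate predecessor of \(z'\) or of
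\(z''\) to its blocking value, we get \(z'\circ z''\) or \(z''\) instead.
These three functions are non-constant and distinct up to negation, while
\((\ast\ast)\) allows only two. So every path \(z\to z'\to z''\) contains a
link between variables of opposite parity.

Let \(J\) consist of those \(j\) for which chain \(j\) contains such a link,
and select one such link for each \(j\in J\). The count above gives
\(\sum_{j\notin J}\ell_j\leq10B+8\).

\emph{Finding the functions \(f_j\).}
Define an assignment \(\sigma\) to the chain variables as follows. For
\(j\in J\), the even variable of the selected link gets its blocking value
\(0\), and the rest of chain \(j\) is neutral. All variables of the other
chains get \(0\). Every \(\gamma_j\) is false under \(\sigma\).

Let \(z\to z'\) be the selected link of chain \(j\in J\), and let \(w\) be the
other node feeding \(G(z)\). Fix all chain variables except \(z,z'\) according
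to \(\sigma\). Then \(w\) computes a function of \(\Phi\) alone, and \(\phi\)
becomes
\begin{equation}\label{eq:local}
(f_j\land z)\lor z'\qquad\text{or}\qquad(f_j\lor z)\land z'.
\end{equation}
For one value of \(f_j\), this function depends on both \(z\) and \(z'\). For
the other value it equals \(z'\). By \((\ast\ast)\), any two
\(\Phi\)-assignments on which \(f_j\) differs give different values to \(w\).
Since \(f_j\) is not constant, \(w\) computes \(\pm f_j\).

We also show that \(G(z')\) is constant under \(\sigma\). Take a
\(\Phi\)-assignment for which \eqref{eq:local} depends on both variables.
There \(G(z)=\pm z\), and \(G(z')\) equals \(\pm(z\lor z')\) or
\(\pm(z\land z')\), respectively. This tells us two things about the
operation of the gate \(G(z')\). It is constant when \(z'\) is blocking, and
it depends on \(z'\) for exactly one value \(a\) of its other argument. The
first fact settles the case where \(z'\) is even. If \(z\) is even, then
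setting \(z=0\) turns \eqref{eq:local} into \(z'\) for every
\(\Phi\)-assignment. Hence \(G(z)\) has the constant value \(a\) under
\(\sigma\), and again \(G(z')\) is constant.

Since \(w\) is not constant under \(\sigma\), one of the gates \(G(z)\) and
\(G(z')\) is constant under \(\sigma\) although only one of its two arguments
is. Different \(j\in J\) give different gates of this kind.

\emph{Removing gates.}
Let \(Z\) be the set of nodes that compute a constant function of \(\Phi\)
under \(\sigma\). Let \(d_1\) and \(d_2\) be the numbers of gates with exactly
one and exactly two arguments in \(Z\). By the previous paragraph,
\(|Z|\geq\Lambda+d_2+|J|\). Every node of \(Z\) except the output has an
outgoing wire, so \(d_1+2d_2\geq|Z|-1\). Thus
\[
d_1+d_2\geq\Lambda+|J|-1.
\]
Under \(\sigma\), each of these \(d_1+d_2\) gates is constant or copies one of
its arguments up to negation. Remove them in topological order, absorbing
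negations into the remaining gates. Up to negation, every non-constant
function computed at a node under \(\sigma\) is still computed at some node.
This gives the required circuit.
\end{proof}

We return to the reduction and let \(x\notin A\). For a good set \(S\) and an
index \(b\in[T]\), define two assignments \(v_0,v_1\) to the variables other
than the chain variables. In both, \(\{i\mid t_i=0\}=S\), and \(\bar y\) has
the same values, chosen to satisfy \(\eta\). In \(v_0\), all variables
\(p_{b',i}\) are false, and \(q_{b',i}\) is true exactly when \(i\in S\). We
obtain \(v_1\) from \(v_0\) by swapping the values of \(p_{b,i}\) and
\(q_{b,i}\) for every \(i\in S\). The swap changes no disjunction
\(p_{b',i}\lor q_{b',i}\), and all conjunctions \(p_{b',i}\land q_{b',i'}\)
stay false. Therefore
\begin{equation}\label{eq:swap}
v_0(f_j)=v_1(f_j)\ \text{ for all }j\in[m],
\qquad v_0(f_0)=0,\qquad v_1(f_0)=1.
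\end{equation}
Every connected set of more than \(n/2\) vertices is good, and such sets
exist by Lemma~\ref{lem:expander}. In particular, \(f_0\) is not constant.

Assume for a contradiction that \(C(\phi)\leq(1+\varepsilon)k\).
By~\eqref{eq:slack}, Lemma~\ref{lem:chains} applies with \(B=3m\). As
\(\ell_0>30m+8\), we have \(0\in J\). The number \(\mu\) of indices outside
\(J\) satisfies
\[
\mu\leq\frac{30m+8}{2\cdot10^5}<\frac{nT}{250}.
\]
Since \(|J|=m+1-\mu\), the circuit provided by the lemma has at most
\(m+\mu+nT/50\) gates. Call one of its nodes \emph{known} if it is a variable
or computes \(\pm f_j\) for some \(j\in[m]\). The functions
\(f_1,\dots,f_m\) are distinct up to negation and are not literals, so at
least \(m-\mu\) gates are known. At most \(2\mu+nT/50\) gates are not.

Start at a node computing \(\pm f_0\) and follow wires backwards, stopping at
known nodes. Let \(K\) be the set of known nodes reached. Their values
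determine the value of \(f_0\). By~\eqref{eq:swap} and because \(f_0\) is not
a literal, the starting node is not known. Suppose that we pass through
\(e\geq1\) gates that are not known. Of the \(2e\) wires entering them, at
least \(e-1\) come from among these same gates. Hence
\[
|K|\leq e+1\leq\frac{nT}{125}+\frac{nT}{50}+1<\frac{nT}{21}.
\]
So there is some \(b\in[T]\) for which the set
\[
X:=\{i\in[n]\mid p_{b,i}\in K\text{ or }q_{b,i}\in K\}
\]
has fewer than \(n/21\) elements. By Lemma~\ref{lem:expander}, some connected
set \(S\) of more than \(n/2\) vertices is disjoint from \(X\), and this set
is good. The assignments \(v_0,v_1\) for \(S\) and \(b\) agree on all
variables in \(K\). By~\eqref{eq:swap}, they also agree on all gates in
\(K\), and yet they give different values to \(f_0\). This contradiction
shows that \(C(\phi)>(1+\varepsilon)k\), and Theorem~\ref{thm:circuit}
follows.

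\begin{thebibliography}{99}

\bibitem{AM}
N.~Alon and W.~Maass.
Meanders and their applications in lower bounds arguments.
\emph{J. Comput. Syst. Sci.}, 37(2):118--129, 1988.

\bibitem{BNS}
L.~Babai, N.~Nisan, and M.~Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space
trade-offs.
\emph{J. Comput. Syst. Sci.}, 45(2):204--232, 1992.

\bibitem{BU}
D.~Buchfuhrer and C.~Umans.
The complexity of Boolean formula minimization.
\emph{J. Comput. Syst. Sci.}, 77(1):142--153, 2011.
Preliminary version in ICALP 2008.

\bibitem{CDJ}
M.~Carmosino, N.~Dang, and T.~Jackman.
Simple circuit extensions for XOR in PTIME.
arXiv:2511.16903, 2025.

\bibitem{DU}
K.~Dick and C.~Umans.
Improved inapproximability factors for some \(\Sigma_2^p\) minimization
problems.
ECCC report TR09-107, 2009.

\bibitem{FKM}
A.~Feldman, J.~de~Kleer, and I.~Matei.
Design space exploration as quantified satisfaction.
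arXiv:1905.02303, 2019.

\bibitem{GG}
O.~Gabber and Z.~Galil.
Explicit constructions of linear-sized superconcentrators.
\emph{J. Comput. Syst. Sci.}, 22(3):407--420, 1981.

\bibitem{GJ}
M.~R. Garey and D.~S. Johnson.
\emph{Computers and Intractability: A Guide to the Theory of
NP-Completeness}.
W.~H. Freeman, 1979.

\bibitem{HW}
E.~Hemaspaandra and G.~Wechsung.
The minimization problem for Boolean formulas.
\emph{SIAM J. Comput.}, 31(6):1948--1958, 2002.

\bibitem{HLW}
S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bull. Amer. Math. Soc.}, 43(4):439--561, 2006.

\bibitem{HR}
P.~Hrube\v{s} and A.~Rao.
Circuits with medium fan-in.
In \emph{Proc. 30th CCC}, 2015.

\bibitem{Ilango}
R.~Ilango.
Constant depth formula and partial function versions of MCSP are hard.
In \emph{Proc. 61st FOCS}, 2020.

\bibitem{ILO}
R.~Ilango, B.~Loff, and I.~C. Oliveira.
NP-hardness of circuit minimization for multi-output functions.
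In \emph{Proc. 35th CCC}, 2020.

\bibitem{Jaakkola}
R.~Jaakkola.
Propositional formula minimization is \(\Sigma_2^p\)-complete under many-one
reductions.
arXiv:2610.34516, 2026.

\bibitem{RY}
A.~Rao and A.~Yehudayoff.
Simplified lower bounds on the multiparty communication complexity of
disjointness.
In \emph{Proc. 30th CCC}, 2015. doi:10.4230/LIPIcs.CCC.2015.88.

\bibitem{Schnorr}
C.-P. Schnorr.
Zwei lineare untere Schranken f\"ur die Komplexit\"at Boolescher Funktionen.
\emph{Computing}, 13:155--171, 1974.

\bibitem{Umans1999}
C.~Umans.
Hardness of approximating \(\Sigma_2^p\) minimization problems.
In \emph{Proc. 40th FOCS}, pages 465--474, 1999.

\bibitem{Umans2001}
C.~Umans.
The minimum equivalent DNF problem and shortest implicants.
\emph{J. Comput. Syst. Sci.}, 63(4):597--611, 2001.

\end{thebibliography}

\end{document}
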